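\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,hmargin={2.7cm,2.7cm},vmargin={3.3cm,3.3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hp}{\widehat{\psi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Wavelets with a Nyquist density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C15, 42C40, 30H20, 46B15}
\keywords{Affine Beurling density, Nyquist density, wavelet frame, Riesz sequence, Cauchy wavelet}

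\begin{document}

\begin{abstract}
We determine all admissible wavelets for which a critical density separates frames from Riesz sequences. In the Hardy space they are the Cauchy wavelets, whose critical density was found by Seip. In $L^2(\R)$ there are none. Every other admissible wavelet generates a frame that is strictly sparser than one of its Riesz sequences. The proof carries the use of selectors and Naimark complements by Bownik and van Velthoven over to the affine group, where the frame measure is no longer conserved.
\end{abstract}

\maketitle

\section{Introduction}
For exponentials and for Gabor systems, a single number lies below the density of every frame and above the density of every Riesz sequence \cite{landau,rs}. Whether wavelet systems have such a Nyquist density is a question that goes back to Daubechies \cite{dau} and Seip \cite{seip}. Accounts of its history can be found in \cite{as,kut}.

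The answer is known to depend on the wavelet: it is positive for the Cauchy wavelets and negative for the Meyer wavelet. This paper decides the question for every admissible wavelet, with no assumptions on smoothness or decay.

\subsection{Prior results}
We use the Fourier transform $\widehat u(\xi)=\int u(t)e^{-2\pi i t\xi}\,dt$. Throughout, $\cH$ is either $L^2(\R)$ or the Hardy space $H^2$ of functions with spectrum in $[0,\infty)$. Expressions carrying a sign $\pm$ that refers to a frequency half-line are taken with both signs for $L^2(\R)$, and with the sign $+$ for $H^2$. A function $\psi\in\cH$ is \emph{admissible} if
\[
0<C_\pm:=\int_0^\infty|\hp(\pm\xi)|^2\,\frac{d\xi}{\xi}<\infty .
\]
In that case we put
\[
\rho_\pm:=\frac1{C_\pm}\int_0^\infty|\hp(\pm\xi)|^2\,d\xi,\qquad \rho_\psi:=\sum_\pm\rho_\pm .
\]

Let $\A=\R\times(0,\infty)$ be the affine group, with product $(b,a)(b',a')=(b+ab',aa')$ and left Haar measure $d\mu=a^{-2}\,db\,da$. For $x=(b,a)$ and $\Lambda\subseteq\A$, write
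\[
\psi_x(t)=a^{-1/2}\psi\big((t-b)/a\big),\qquad \cW(\psi,\Lambda)=\{\psi_\lambda\}_{\lambda\in\Lambda}.
\]
The window $Q_h=\{(b,a):|\log a|\le h/2,\ |b|\le ha/2\}$ has measure $h^2$. The \emph{affine Beurling densities} of Heil and Kutyniok \cite{hk} are
\[
D^-(\Lambda)=\liminf_{h\to\infty}\inf_{y\in\A}\frac{\#(\Lambda\cap yQ_h)}{h^2},\qquad
D^+(\Lambda)=\limsup_{h\to\infty}\sup_{y\in\A}\frac{\#(\Lambda\cap yQ_h)}{h^2}.
\]
For the grid $\{(kb_0a_0^j,a_0^j)\}_{j,k\in\Z}$ both are equal to $1/(b_0\log a_0)$.

We say that $\psi$ \emph{has a Nyquist density} if there is a number $\rho$ such that
\begin{enumerate}[-]
\item $D^+(\Lambda)\ge\rho$ whenever $\cW(\psi,\Lambda)$ is a frame for $\cH$;
\item $D^-(\Lambda)\le\rho$ whenever $\cW(\psi,\Lambda)$ is a Riesz sequence.
\end{enumerate}
This requirement is deliberately weak. If it fails, so does the version with $D^+$ and $D^-$ interchanged.

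A \emph{Cauchy wavelet} is a function $\psi\in H^2$ with
\begin{equation}\label{cauchy}
\hp(\xi)=C\xi^{\gamma}e^{-2\pi\zeta\xi}\quad(\xi>0),\qquad C\ne0,\ \re\gamma>0,\ \re\zeta>0 .
\end{equation}
Seip's density theorems for Bergman spaces have the following consequence. The passage to affine densities is carried out in Section \ref{sec:dens}.

\begin{theorem}[\cite{seip}]\label{thm:seip}
Every Cauchy wavelet $\psi$ has the Nyquist density $\rho_\psi$ in $H^2$.
\end{theorem}

On the other hand, Daubechies \cite{dau} showed that the dyadic system of the Meyer wavelet remains a Riesz basis when the translation step is changed slightly. This wavelet therefore has no Nyquist density. Balan \cite{balan} extended the argument to further wavelets, but the method needs a Riesz basis to start from. For general wavelets there are density conditions that are qualitative or involve the frame bounds \cite{hk,kut,sz}. For Laguerre wavelets, a critical value is known among orbits of Fuchsian groups \cite{as}. To our knowledge, it was open whether any wavelet other than \eqref{cauchy} has a Nyquist density.

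\subsection{New results}
Our main theorem is the converse of Theorem \ref{thm:seip}.

\begin{theorem}\label{thm:main}
Let $\psi\in\cH$ be admissible.
\begin{enumerate}[(i)]
\item If $\cH=H^2$, then $\psi$ has a Nyquist density if and only if it is a Cauchy wavelet.
\item If $\cH=L^2(\R)$, then $\psi$ has no Nyquist density.
\end{enumerate}
Thus, unless $\psi$ is a Cauchy wavelet, there are a frame $\cW(\psi,\Lambda_1)$ for $\cH$ and a Riesz sequence $\cW(\psi,\Lambda_2)$ with
\[
D^+(\Lambda_1)<D^-(\Lambda_2).
\]
\end{theorem}

The same sets are counterexamples for Seip's hyperbolic densities, by Lemma \ref{lem:compare}. They are irregular, and we make no claim about the problem restricted to grids.

Cauchy wavelets are known to be the only ones with an essentially holomorphic wavelet transform \cite{ab,hkpa}. Theorem \ref{thm:main} shows that a density theorem is not possible without this holomorphy.

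One step of the proof identifies the only possible value of a Nyquist density.

\begin{theorem}\label{thm:near}
Let $\psi\in\cH$ be admissible and $\ve>0$. There are a frame $\cW(\psi,\Lambda_1)$ and a Riesz sequence $\cW(\psi,\Lambda_2)$ with $D^+(\Lambda_1)\le\rho_\psi+\ve$ and $D^-(\Lambda_2)\ge\rho_\psi-\ve$.
\end{theorem}

The gap in Theorem \ref{thm:main} can be large. For the Shannon wavelet, whose orthonormal basis has density $1/\log2$, we obtain frames of upper density below $1+\ve$ and Riesz sequences of lower density above $2-\ve$; see Theorem \ref{thm:band}.

\subsection{Methods}
We build on the way in which Bownik and van Velthoven \cite{bv1,bv2} reach the critical density in spaces with the weak annular decay property. They track the frame measure, that is, the local averages of the squared norms of the canonical Parseval frame. They then apply a selector form of Weaver's conjecture inside the cells of a partition, and pass between frames and Riesz sequences by a Naimark complement.

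In their setting the total frame measure per unit volume is the same for all frames. The affine group has no such conservation law, and we exploit this. For a weight $w$ on $\A$, the continuous frame $\{\psi_x\}$ with measure $w\,d\mu$ has a frame measure $\rho_w\,d\mu$. A selector theorem, applied to a sampled frame and to its Naimark complement, produces both a frame and a Riesz sequence that follow this measure cell by cell. Hence a Nyquist density forces the mean of $\rho_w$ to be independent of $w$. Expanding in $w$ turns this invariance into differential equations for the modulus and the phase of $\hp$, which we solve.

\subsection{Organization}
Section \ref{sec:prelim} contains the selector theorem and its consequence for continuous frames. Section \ref{sec:affine} treats densities and frame measures on the affine group, and proves Theorems \ref{thm:seip} and \ref{thm:near}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Section \ref{sec:examples} gives examples.

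\section{Preliminaries on frames and Riesz sequences}\label{sec:prelim}
In this section $\mathcal K$ is a separable Hilbert space and index sets are countable.

\subsection{Continuous frames}
A measurable family $\{\varphi_x\}_{x\in X}$ in $\mathcal K$, over a $\sigma$-finite measure space $(X,m)$, is a \emph{continuous Parseval frame} if $\int|\langle u,\varphi_x\rangle|^2\,dm(x)=\|u\|^2$ for all $u\in\mathcal K$. We use Bownik's nearly tight form of the discretization theorem of Freeman and Speegle \cite{fs}.

\begin{theorem}[\cite{bow}]\label{thm:disc}
Let $\{\varphi_x\}_{x\in X}$ be a continuous Parseval frame with $\sup_x\|\varphi_x\|<\infty$, and let $0<\delta<1$. There are $M>0$ and points $x_i\in X$, $i\in I$, possibly repeated, such that $\{\varphi_{x_i}\}_{i\in I}$ is a frame with bounds $(1-\delta)M$ and $(1+\delta)M$.
\end{theorem}

\subsection{Naimark complements}
For an operator $G$ on $\ell^2(I)$ and $S\subseteq I$, let $G_S$ be its compression to $\ell^2(S)$. The Gram matrix $G$ of a Parseval frame is an orthogonal projection, and $\Id-G$ is the Gram matrix of its Naimark complement. The next observation is standard; cf.\ \cite{bcms}.

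\begin{lemma}\label{lem:naimark}
Let $\{g_i\}_{i\in I}$ be a Parseval frame with Gram matrix $G$. If $(\Id-G)_S\ge c\Id$ with $c>0$, then $\{g_i\}_{i\in I\setminus S}$ is a frame with lower bound $c$.
\end{lemma}
\begin{proof}
Since $G_S\le(1-c)\Id$, the system $\{g_i\}_{i\in S}$ has Bessel bound $1-c$. Subtract this from the Parseval identity.
\end{proof}

\subsection{Selectors}
We need to select almost as many vectors from each block as the trace of the block permits. The proof is an adaptation of the barrier method of Marcus, Spielman and Srivastava \cite{mss2}, in the form for principal submatrices due to Ravichandran \cite{rav} and Leake and Ravichandran \cite{lr}.

A real polynomial $p$ in $n$ variables is \emph{stable} if it has no zero with all coordinates in the open upper half-plane. Examples are $\det(G+\sum_jz_jP_j)$, where $G$ is Hermitian and the $P_j$ are orthogonal projections with sum $\Id$. Differentiating in a direction with nonnegative entries, identifying variables, or fixing a variable at a real value gives a stable polynomial or zero.

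A point $z\in\R^n$ is \emph{above the roots} of $p$ if $p>0$ on $z+[0,\infty)^n$. On the set of such points, the functions $\Phi^i_p=\partial_ip/p$ are nonnegative, and they are nonincreasing and convex in each variable \cite[Section 5]{mss2}.

\begin{lemma}\label{lem:barrier}
Let $z$ be above the roots of a stable polynomial $p$. Suppose that $s\ge1$, $\partial_j^sp\ne0$, $\delta>0$ and $\delta\Phi^j_p(z)<1$. Then $z'=z-(s-1)\delta e_j$ is above the roots of $\partial_j^sp$, and
\[
\Phi^i_{\partial_j^sp}(z')\le\Phi^i_p(z)\qquad\text{for all } i\ne j.
\]
\end{lemma}
\begin{proof}
Put $p_l=\partial_j^lp$ and $z_l=z-l\delta e_j$, and let $l<s$. If $\Phi^j_{p_l}$ vanished at a point above the roots of $p_l$, it would vanish on an orthant by monotonicity, contradicting $p_{l+1}\neq0$. So every point above the roots of $p_l$ is above the roots of $p_{l+1}$. At such points,
\begin{equation}\label{eq:phi}
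\Phi^i_{p_{l+1}}=\Phi^i_{p_l}+\partial_j\Phi^i_{p_l}/\Phi^j_{p_l}.
\end{equation}

We claim that for $0\le l<s$ the point $z_l$ is above the roots of $p_l$ and $\delta\Phi^j_{p_l}(z_l)<1$. Assume this for some $l<s-1$, and write $\Phi=\Phi^j_{p_l}$. For $v\in[0,\infty)^n$, the zeros $u_k$ of $u\mapsto p_l(z_l+v+ue_j)$ are negative, and $\sum_k|u_k|^{-1}=\Phi(z_l+v)<1/\delta$. They are therefore less than $-\delta$, so $z_{l+1}$ is above the roots of $p_l$. In the $j$th variable, $1/\Phi$ is a multiple of a harmonic mean of positive affine functions, and hence concave. Thus
\[
\frac1{\Phi(z_l)}\le\frac1{\Phi(z_{l+1})}-\delta\,\frac{\partial_j\Phi(z_{l+1})}{\Phi(z_{l+1})^2}.
\]
Multiply by $\Phi(z_l)\Phi(z_{l+1})$ and use $\delta\Phi(z_l)<1$ and \eqref{eq:phi}. This gives $\Phi^j_{p_{l+1}}(z_{l+1})\le\Phi(z_l)$, and the claim follows by induction.

Now let $i\ne j$. By \eqref{eq:phi}, $\Phi^i_{p_1}(z_0)\le\Phi^i_{p_0}(z_0)$. For $1\le l<s$, the claim, \eqref{eq:phi} and convexity give
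\[
\Phi^i_{p_{l+1}}(z_l)\le\Phi^i_{p_l}(z_l)+\delta\,\partial_j\Phi^i_{p_l}(z_l)\le\Phi^i_{p_l}(z_{l-1}).
\]
Chaining these inequalities completes the proof.
\end{proof}

\begin{theorem}\label{thm:selector}
Let $0\le G\le\Id$ on $\ell^2(I)$, and let $\{I_j\}$ be a partition of $I$ into finite sets. Suppose that $\eta>0$ and integers $t_j\ge0$ satisfy
\[
\tr G_{I_j}\ge t_j+1+\eta\,\#I_j\qquad\text{for all } j.
\]
Then there is $S\subseteq I$ with $\#(S\cap I_j)=t_j$ for all $j$ and $G_S\ge(\eta^2/4)\Id$.
\end{theorem}
\begin{proof}
By a diagonal argument we may assume that $I$ is finite. Let $P_j$ be the projection onto $\ell^2(I_j)$, and put
\[
N_j=\#I_j,\qquad \nu_j=N_j^{-1}\tr G_{I_j},\qquad s_j=N_j-t_j,\qquad y=\eta/2.
\]
The point $(y,\dots,y)$ is above the roots of $p(z)=\det(G+\sum_jz_jP_j)$. Since $(G+y\Id)^{-1}\le G/(1+y)+(\Id-G)/y$, we have
\[
\Phi^j_p(y,\dots,y)\le N_j\frac{1-\nu_j+y}{y(1+y)}<\frac{s_j-1}{y(1+y)}.
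\]
The last step uses $s_j-1\ge N_j(1-\nu_j+\eta)$. Apply Lemma \ref{lem:barrier} to each variable in turn, with $\delta=y(1+y)/(s_j-1)$. It follows that $(-y^2,\dots,-y^2)$ is above the roots of $\prod_j\partial_j^{s_j}p$.

For $U\subseteq I$ with $\#(U\cap I_j)\ge t_j$ for all $j$, let
\[
q_U(u)=\sum_S\det(G_S+u\Id),
\]
where $S$ runs over the subsets of $U$ with $\#(S\cap I_j)=t_j$ for all $j$. On the diagonal, $\prod_j\partial_j^{s_j}p$ is a positive multiple of $q_I$. So all zeros of $q_I$ are less than $-y^2$.

Put $d_k=\#(U\cap I_k)-t_k$, and suppose that $d_j\ge1$. Let $Z$ be a diagonal matrix with one variable for each element of $U$, and let $D_k=\sum_{i\in U\cap I_k}\partial_i$. A convex combination $\sum_{i\in U\cap I_j}c_iq_{U\setminus\{i\}}$ is a positive multiple of
\[
\Big(\sum_ic_i\partial_i\Big)D_j^{d_j-1}\prod_{k\ne j}D_k^{d_k}\det(G_U+Z)\Big|_{Z=u\Id},
\]
and so it has only real zeros. The polynomials $q_{U\setminus\{i\}}$, $i\in U\cap I_j$, have the same degree, positive leading coefficients and sum $d_jq_U$. By \cite[Lemmas 4.2 and 4.5]{mss1}, the largest zero of one of them is at most that of $q_U$. Starting from $U=I$ and deleting one index at a time, we reach a set $S$ for which all zeros of $\det(G_S+u\Id)$ are less than $-y^2$.
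\end{proof}

\subsection{Sampling with local counts}
The following result needs no geometry of the index space.

\begin{proposition}\label{prop:cells}
Let $\{\varphi_x\}_{x\in X}$ be a continuous Parseval frame of unit vectors over $(X,m)$, and let $0<\ve<1$. Let $\{X_j\}$ be a countable measurable partition of $X$ with $8/\ve\le m(X_j)<\infty$. Then there are a frame $\{\varphi_\lambda\}_{\lambda\in\Lambda_1}$ and a Riesz sequence $\{\varphi_\lambda\}_{\lambda\in\Lambda_2}$ such that, for all $j$,
\[
\#(\Lambda_1\cap X_j)\le(1+\ve)m(X_j),\qquad\#(\Lambda_2\cap X_j)\ge(1-\ve)m(X_j).
\]
\end{proposition}
\begin{proof}
Write $m_j=m(X_j)$, and let $(e_j)$ be the standard basis of $\ell^2$. The vectors $\varphi_x\oplus\sigma m_j^{-1/2}e_j$, with $x\in X_j$ and $\sigma\in\{-1,1\}$, form a bounded continuous Parseval frame for $\mathcal K\oplus\ell^2$ when the sign carries the uniform probability measure. Apply Theorem \ref{thm:disc} to it with $\delta=\ve/10$. By repeating all samples we may assume that $M\ge4$.

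Let $I_j=\{i:x_i\in X_j\}$ and $N_j=\#I_j$. Testing on $0\oplus e_j$ shows that
\[
(1-\delta)Mm_j\le N_j\le(1+\delta)Mm_j .
\]
Testing on $\mathcal K\oplus0$ shows that $\{\varphi_{x_i}\}$ has frame bounds $(1\pm\delta)M$. The squared norms of its canonical Parseval frame lie between the reciprocals of these bounds. So the Gram matrix $G$ of that Parseval frame satisfies
\[
|\tr G_{I_j}-m_j|\le\ve m_j/4 .
\]

Put $\eta=\ve/(4M)$, so that $3\ve m_j/4-2\ge\ve m_j/2\ge\eta N_j$. Theorem \ref{thm:selector} applies to $G$ with $t_j=\lceil(1-\ve)m_j\rceil$ and yields $\Lambda_2$. It also applies to $\Id-G$ with $t_j=N_j-\lfloor(1+\ve)m_j\rfloor\ge0$. By Lemma \ref{lem:naimark}, the indices that are not selected give a frame with $\lfloor(1+\ve)m_j\rfloor$ points in $X_j$. The multiplicities of these points are at most the Bessel bound, so deleting repetitions leaves a frame.
\end{proof}

\section{Wavelets on the affine group}\label{sec:affine}

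\subsection{Assumptions}
Multiplying $\hp$ by a positive constant on each half-line amounts to applying an invertible operator that commutes with translations and dilations. We may thus assume from now on that $C_\pm=1$. Then $\|\psi\|^2=\rho_\psi$, and $Wu(x)=\langle u,\psi_x\rangle$ defines an isometry $W:\cH\to L^2(\A,\mu)$. We set
\[
p_\pm(u)=|\hp(\pm e^u)|^2,\qquad R(\xi)=\int_0^\infty a|\hp(a\xi)|^2\,\frac{da}a .
\]
The functions $p_\pm$ are probability densities on $\R$, and $R(\pm\xi)=\rho_\pm/\xi$ for $\xi>0$.

For bounded measurable $f$ on $\A$, let $T_f=W^*fW$. If $f(b,a)=g(a)e^{2\pi ikb}$, then Plancherel's theorem gives
\begin{equation}\label{eq:shift}
\widehat{T_fu}(\xi+k)=\widehat u(\xi)\int_0^\infty g(a)\,\hp(a(\xi+k))\overline{\hp(a\xi)}\,\frac{da}a .
\end{equation}

\subsection{Beurling densities}\label{sec:dens}
Identify $(b,a)$ with $b+ia$, and let $\varrho(x,y)=|x-y|/|x-\bar y|$. Seip's densities $D_S^-(\Lambda)$ and $D_S^+(\Lambda)$ are the $\liminf_{r\to1}\inf_y$ and the $\limsup_{r\to1}\sup_y$ of
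\[
\Big(\log\frac1{1-r}\Big)^{-1}\sum_{\lambda\in\Lambda,\ 1/2<\varrho(\lambda,y)<r}\log\frac1{\varrho(\lambda,y)}.
\]

\begin{lemma}\label{lem:compare}
Suppose that hyperbolic unit discs contain a bounded number of points of $\Lambda$. For every compact $Q\subseteq\A$ of positive measure,
\[
\inf_{y}\frac{\#(\Lambda\cap yQ)}{\mu(Q)}\le\frac{D_S^-(\Lambda)}{2\pi}\le\frac{D_S^+(\Lambda)}{2\pi}\le\sup_y\frac{\#(\Lambda\cap yQ)}{\mu(Q)}.
\]
\end{lemma}
\begin{proof}
All constants below are uniform over left translates of $\Lambda$, so it suffices to estimate Seip's sum at the point $i$. Let
\[
\Gamma(x)=\tfrac12\big(1-\varrho(x,i)^2\big)=2a/|x+i|^2,\qquad \delta=(1-r^2)/2,\qquad \Gamma_\delta=\Gamma\one_{\{\Gamma>\delta\}} .
\]
The disc $\{\Gamma>\delta\}$ has measure $2\pi/\delta-4\pi$. Hence $\int\Gamma_\delta\,d\mu=2\pi\log\frac1{1-r}+O(1)$. Since $\log(1/\varrho)=\Gamma+O(\Gamma^2)$ for $\varrho>1/2$, Seip's sum equals $\sum_\lambda\Gamma_\delta(\lambda)+O(1)$.

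Inversion transforms $d\mu$ into $a\,d\mu$, so
\[
\int_\A\Gamma_\delta(y)\,\#(\Lambda\cap yQ)\,d\mu(y)=\sum_{\lambda\in\Lambda}\int_Q\Gamma_\delta(\lambda q^{-1})\,a_q\,d\mu(q).
\]
Uniformly for $q\in Q$, the number $\Gamma(\lambda q^{-1})$ is comparable to $\Gamma(\lambda)$, and
\[
a_q\Gamma(\lambda q^{-1})=\Gamma(\lambda)\big(1+O(a_\lambda/|\lambda+i|)\big).
\]
The error terms have a bounded sum, because $a^2/|x+i|^3$ is $\mu$-integrable. The points with $\Gamma(\lambda)$ comparable to $\delta$ also contribute $O(1)$. The right-hand side is therefore $\mu(Q)\sum_\lambda\Gamma_\delta(\lambda)+O(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seip}]
Let $\psi$ be as in \eqref{cauchy}, so that $\rho_\psi=\re\gamma/(2\pi\re\zeta)$. Put $x_0=(\im\zeta,\re\zeta)\in\A$. Then
\[
\langle u,\psi_x\rangle=\bar C a^{1/2+\bar\gamma}F(xx_0),\qquad F(z)=\int_0^\infty\widehat u(\xi)\xi^{\bar\gamma}e^{2\pi iz\xi}\,d\xi .
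\]
The map $u\mapsto F$ is a multiple of a unitary onto the Bergman space with weight $(\im z)^{2\re\gamma-1}$. So frames and Riesz sequences correspond to sampling and interpolation sets $\Lambda x_0$.

By \cite{seip}, a sampling set has a separated subset with $D_S^->\re\gamma$, and an interpolation set is separated with $D_S^+<\re\gamma$. Apply Lemma \ref{lem:compare} with $Q=Q_hx_0$, which has measure $h^2/\re\zeta$. This gives $D^+(\Lambda)>\rho_\psi$ for frames and $D^-(\Lambda)<\rho_\psi$ for Riesz sequences.
\end{proof}

\subsection{The frame measure of a weight}
A \emph{weight} is a measurable function $w$ on $\A$ that lies between two positive constants. Its \emph{frame measure} is $\rho_w\,d\mu$, where
\[
\rho_w(x)=w(x)\langle T_w^{-1}\psi_x,\psi_x\rangle .
\]
The function $\rho_w$ also lies between two positive constants, and $\rho_1\equiv\rho_\psi$. We define $D^\pm(\rho_w)$ as before, with $\int_{yQ_h}\rho_w\,d\mu$ in place of $\#(\Lambda\cap yQ_h)$. The case $w=1$ of the next result is Theorem \ref{thm:near}.

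\begin{proposition}\label{prop:weight}
For every weight $w$ and every $\ve>0$, there are a frame $\cW(\psi,\Lambda_1)$ and a Riesz sequence $\cW(\psi,\Lambda_2)$ with
\[
D^+(\Lambda_1)\le D^+(\rho_w)+\ve,\qquad D^-(\Lambda_2)\ge D^-(\rho_w)-\ve .
\]
\end{proposition}
\begin{proof}
The normalizations of the vectors $T_w^{-1/2}\psi_x$ form a continuous Parseval frame for the measure $\rho_w\,d\mu$. Fix $0<\tau<1$, and partition $\A$ into the cells
\[
[kLe^{n\tau},(k+1)Le^{n\tau})\times[e^{n\tau},e^{(n+1)\tau}),\qquad n,k\in\Z .
\]
Each has Haar measure $L(1-e^{-\tau})$. For large $L$, Proposition \ref{prop:cells} applies with $\tau$ in place of $\ve$. The resulting sets give a frame and a Riesz sequence of wavelets, because $T_w$ is invertible and the normalizing factors are bounded above and below.

Consider the cells that meet a window $yQ_h$ without being contained in it. Those in the top and bottom layers have total measure $O(h)$. In each of the at most $h/\tau$ other layers, they have measure at most $(2\tau h+4L)\tau$. Their total measure is thus at most $2\tau h^2+O(h)$, uniformly in $y$. Summing the cell counts gives the two inequalities with an error $O(\tau)$.
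\end{proof}

\subsection{Perturbations in a strip}
Let $\mathcal F$ be the class of bounded real measurable functions on $\A$ that are periodic in $b$ and vanish outside some strip $\Sigma=\{|\log a|<\ell\}$. For $f\in\mathcal F$ with $\|f\|_\infty\le1/2$, the function $\sigma_f=\rho_{1+f}-\rho_\psi$ is periodic in $b$. The Neumann series gives
\begin{equation}\label{eq:series}
\sigma_f(x)=\sum_{n\ge1}(-1)^n\Big(\langle T_f^n\psi_x,\psi_x\rangle-f(x)\langle T_f^{n-1}\psi_x,\psi_x\rangle\Big).
\end{equation}
By \eqref{eq:shift}, the function
\[
\omega(a)=\one_\Sigma(x)+\|\one_\Sigma W\psi_x\|^2
\]
depends only on $a$, and $\int\omega(a)\,da/a=2\ell(1+\rho_\psi)$. The $n$th term of \eqref{eq:series} is $O(\|f\|_\infty^n\,\omega(a))$, uniformly in $n$. Writing $\mathbb M$ for the mean in $b$, we may therefore define
\begin{equation}\label{eq:J}
J(f)=\int_0^\infty\mathbb M\sigma_f\,\frac{da}a=\sum_{n\ge1}(-1)^nJ_n(f),
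\end{equation}
where $J_n$ is homogeneous of degree $n$. The number $J(f)$ is the frame measure that the perturbation creates. Repeating the perturbation at widely separated scales turns it into a change of density.

\begin{proposition}\label{prop:repeat}
Let $f\in\mathcal F$ with $\|f\|_\infty\le1/2$. For $P>2\ell$, put $f_n(x)=f(e^{-nP}b,e^{-nP}a)$ and $w=1+\sum_{n\in\Z}f_n$. Then both $D^+(\rho_w)$ and $D^-(\rho_w)$ are equal to
\[
\rho_\psi+\frac{J(f)+o(1)}P\qquad\text{as }P\to\infty .
\]
\end{proposition}
\begin{proof}
Let $\chi_n$ be the indicator of the strip $|\log a-nP|<\ell$. Put $\chi=\sum_n\chi_n$, $K=\chi WW^*\chi$ and $K_0=\sum_n\chi_nK\chi_n$.

We first show that $\|K-K_0\|\to0$. Let $E_n$ be the Fourier projection onto the set where $-P/2\le\log|\xi|+nP<P/2$. Write $\chi W=Y+Z$, where $Y=\sum_n\chi_nWE_n$. By \eqref{eq:shift} and the disjointness of the strips,
\[
\|Z\|^2\le\max_\pm\int_{|u|\ge P/2-\ell}p_\pm(u)\,du\longrightarrow0 .
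\]
The operator $YY^*$ is block diagonal with respect to the strips, so $\|K-K_0\|\to0$.

With $F=\sum_nf_n$, we have
\[
T_w^{-1}-\Id=\sum_{j\ge1}(-1)^jW^*F(KF)^{j-1}W .
\]
If $K$ is replaced by $K_0$, the series becomes $\sum_n(T_{1+f_n}^{-1}-\Id)$. Put $d_n(x)=\langle(T_{1+f_n}^{-1}-\Id)\psi_x,\psi_x\rangle$. Since $\sum_j(j-1)2^{-j}=1$, we obtain
\[
\Big|\langle T_w^{-1}\psi_x,\psi_x\rangle-\rho_\psi-\sum_nd_n(x)\Big|\le\|K-K_0\|\,\|\chi W\psi_x\|^2 .
\]
Moreover $|d_n(x)|\le\|\chi_nW\psi_x\|^2$. So for $x$ in the $k$th strip,
\[
\sum_{n\ne k}|d_n(x)|\le\int_{|\log a_y|\ge P-2\ell}|\langle\psi,\psi_y\rangle|^2\,d\mu(y)\longrightarrow0 .
\]
As $\sigma_{f_n}=f_n\rho_\psi+(1+f_n)d_n$, these estimates give
\begin{equation}\label{eq:approx}
\Big|\rho_w(x)-\rho_\psi-\sum_n\sigma_f(e^{-nP}b,e^{-nP}a)\Big|\le\delta_P\sum_n\omega(e^{-nP}a),\qquad\delta_P\to0 .
\end{equation}

It remains to average over $yQ_h$, with $P$ fixed. This means averaging over $b$ in an interval of length $ha$, and then over $\log a$ in an interval of length $h$. If $L$ is a period of $f$, the first average of $\sigma_f(\cdot,a)$ differs from $\mathbb M\sigma_f$ by
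\[
O\big(\omega(a)\min\{1,L/(ha)\}\big).
\]
The integral of this error against $da/a$ tends to zero as $h\to\infty$. For $v\in L^1(\R)$, the average of $\sum_nv(s-nP)$ over any interval of length $h$ is $P^{-1}\int v+O(\|v\|_1/h)$. Applying both facts to \eqref{eq:approx} proves the proposition.
\end{proof}

\section{Wavelets with a Nyquist density}\label{sec:main}
In the three lemmas of this section we assume that
\begin{equation}\label{eq:vanish}
J_n(f)=0\qquad\text{for all } n\ge1 \text{ and all } f\in\mathcal F .
\end{equation}
We only use functions of the form
\begin{equation}\label{eq:test}
f(b,a)=f_0(a)+g(a)e^{2\pi ikb}+\overline{g(a)}e^{-2\pi ikb},
\end{equation}
where $k>0$, $f_0,g\in C_c^\infty(0,\infty)$ and $f_0$ is real. By \eqref{eq:shift}, the operators $T_f$ and $T_{af}$ are finite sums of weighted frequency shifts, and so are their products. For such an operator $X$, let $[X](\xi)$ be the weight of the shift by zero. Taking the mean in \eqref{eq:series} and integrating in $a$ gives
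\begin{equation}\label{eq:Jn}
J_n(f)=\int_\R\Big([T_f^n]\,R-[T_{af}T_f^{n-1}]\Big)\,d\xi .
\end{equation}
All terms are absolutely integrable. Indeed, by the Cauchy--Schwarz inequality in \eqref{eq:shift}, each bracket is bounded by a multiple of $[T_{\one_\Sigma}]$, which is integrable against both $d\xi$ and $R\,d\xi$.

Perturbations that depend only on the scale determine the modulus of $\hp$.

\begin{lemma}\label{lem:modulus}
There are $c_\pm,\beta_\pm>0$ such that, with $\alpha_\pm=\beta_\pm\rho_\pm$,
\[
|\hp(\pm\xi)|^2=c_\pm\xi^{\alpha_\pm}e^{-\beta_\pm\xi}\qquad\text{for a.e. }\xi>0 .
\]
\end{lemma}
\begin{proof}
Take $g=0$ and $F(s)=f_0(e^s)$. Put $r_\pm(u)=(e^u-\rho_\pm)p_\pm(u)$, which is integrable, and write $F\star p(v)=\int F(s)p(s+v)\,ds$. Substituting $\xi=\pm e^v$ in \eqref{eq:Jn} gives
\[
\sum_\pm\int_\R(F\star p_\pm)^{n-1}(F\star r_\pm)\,dv=0 .
\]
Let $\tilde p(t)=\int p(u)e^{-itu}\,du$. For a tuple $\mathbf t=(t_1,\dots,t_n)$ with sum zero, define
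\[
\Pi_\pm(\mathbf t)=\prod_i\tilde p_\pm(t_i),\qquad X_\pm(\mathbf t)=\sum_j\tilde r_\pm(t_j)\prod_{i\ne j}\tilde p_\pm(t_i).
\]
Polarize in $F$ and pass to Fourier transforms. Tensor products of test functions span a dense subspace of the Schwartz space, and $X_\pm$ is bounded and continuous. Hence
\begin{equation}\label{eq:X}
\sum_\pm X_\pm(\mathbf t)=0\qquad\text{for all tuples with sum zero.}
\end{equation}

We claim that each $X_\pm$ vanishes. Only the case of two signs needs an argument. Under concatenation of tuples,
\[
X_\pm(\mathbf t\mathbf t')=X_\pm(\mathbf t)\Pi_\pm(\mathbf t')+\Pi_\pm(\mathbf t)X_\pm(\mathbf t').
\]
Suppose first that $\Pi_+(\mathbf t')\ne\Pi_-(\mathbf t')$ for some $\mathbf t'$. Then \eqref{eq:X} for $\mathbf t'$ and $\mathbf t'\mathbf t'$ gives $X_\pm(\mathbf t')=0$. Next, \eqref{eq:X} for $\mathbf t$ and $\mathbf t\mathbf t'$ gives $X_\pm(\mathbf t)=0$ for every $\mathbf t$.

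Suppose instead that $\Pi_+=\Pi_-$. Pairs and triples show that $\tilde p_-/\tilde p_+$ is unimodular and multiplicative near zero. So it equals $e^{-itu_0}$ there, for some $u_0\in\R$. The tuples
\begin{equation}\label{eq:tuple}
(t,-t/n,\dots,-t/n),\qquad n\text{ large},
\end{equation}
extend the identity $\tilde p_-(t)=e^{-itu_0}\tilde p_+(t)$ to all $t$. Then $p_-=p_+(\cdot-u_0)$ and $r_-=e^{u_0}r_+(\cdot-u_0)$. Hence $X_-=e^{u_0}X_+$, and the claim follows from \eqref{eq:X}.

Now fix a sign and omit it. Triples show that the continuous function $\tilde r/\tilde p$ is additive near zero. So it equals $ict$ there, for some constant $c$. The tuples \eqref{eq:tuple} give $\tilde r(t)=ict\,\tilde p(t)$ for all $t$, that is,
\[
(e^u-\rho)p=cp'
\]
in the sense of distributions. The left-hand side is real and nonzero, so $c$ is real and nonzero. Thus $p$ is a multiple of $\exp((e^u-\rho u)/c)$. Integrability forces $c=-1/\beta$ with $\beta>0$.
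\end{proof}

We turn to perturbations that depend on time. Write $v^+(\xi)=v(\xi+k)$ for any function $v$, and put
\[
F_a(\xi)=\hp(a(\xi+k))\overline{\hp(a\xi)},\qquad A=\int g(a)F_a\,\frac{da}a,\qquad B=\int a\,g(a)F_a\,\frac{da}a,
\]
and
\[
E=|A|^2(R+R^+)-2\re(B\bar A).
\]
For $f_0=0$ we have $[T_f^2](\xi)=|A(\xi)|^2+|A(\xi-k)|^2$ and $[T_{af}T_f](\xi)=(A\bar B)(\xi)+(\bar AB)(\xi-k)$. Therefore $J_2(f)=0$ reads
\begin{equation}\label{eq:second}
\int_\R E\,d\xi=0 .
\end{equation}

We will let $g(a)\,da/a$ tend to a point mass at some $a_0$. Then $A\to F_{a_0}$ and $B\to a_0F_{a_0}$ in measure, since dilation is continuous on $L^2$. By Lemma \ref{lem:modulus}, $A$ and $B$ decay exponentially and vanish to a positive power at $0$ and $-k$, uniformly in this limit. Dominated convergence therefore applies to all integrals below.

\begin{lemma}\label{lem:real}
Condition \eqref{eq:vanish} cannot hold if $\cH=L^2(\R)$.
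\end{lemma}
\begin{proof}
Let $\Psi=|\hp|^2$. By Lemma \ref{lem:modulus}, $\Psi$ is continuous, $\Psi(0)=0$, and $(R-1)\Psi=\pm\Psi'/\beta_\pm$ on the two half-lines. Concentrating $g$ at $a_0=1$ in \eqref{eq:second} gives
\[
\int_\R\Psi\Psi^+\big((R-1)+(R^+-1)\big)\,d\xi=0 .
\]
On $(0,\infty)$ and on $(-\infty,-k)$, the integrand is a constant multiple of $(\Psi\Psi^+)'$, and its integral is zero. On $(-k,0)$ it equals $\Psi(\Psi^+)'/\beta_+-\Psi'\Psi^+/\beta_-$. Integration by parts leaves
\[
\Big(\frac1{\beta_+}+\frac1{\beta_-}\Big)\int_{-k}^0\Psi(\xi)\Psi'(\xi+k)\,d\xi=0 .
\]
This is impossible for $k<\rho_+$, because $\Psi'>0$ on $(0,\rho_+)$.
\end{proof}

In the Hardy space, the terms of third order determine the phase.

\begin{lemma}\label{lem:phase}
If $\cH=H^2$, then $\psi$ is a Cauchy wavelet.
\end{lemma}
\begin{proof}
We omit the index $+$ from $\alpha$ and $\beta$. The functions $A$ and $E$ are zero for $\xi\le0$. Let $N=[T_{f_0}]$ and $N_1=[T_{af_0}]$. Consider the part of \eqref{eq:Jn}, for $n=3$, that is linear in $f_0$ and quadratic in $g$. Its two terms are the integrals of
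\[
|A|^2\big((2N+N^+)R+(2N^++N)R^+\big)\quad\text{and}\quad|A|^2(N_1+N_1^+)+2\re(B\bar A)(N+N^+).
\]
This part vanishes by \eqref{eq:vanish}, since $f_0$ and $g$ can be scaled independently. Lemma \ref{lem:modulus} gives $NR-N_1=N'/\beta$, and therefore
\[
\int_0^\infty\Big(\beta E\,(N+N^+)+|A|^2(N+N^+)'\Big)\,d\xi=0 .
\]
With $E_*=E+E(\cdot-k)$ and $V=|A|^2+|A(\cdot-k)|^2$, this says that $\int_0^\infty(\beta E_*N+VN')\,d\xi=0$.

Concentrating $f_0$ at a point, we may take $N(\xi)=\xi^\alpha e^{-s\xi}$ with any $s>0$. Thus
\[
\int_0^\infty\xi^\alpha\Big(\beta E_*+\frac{\alpha V}\xi\Big)e^{-s\xi}\,d\xi=s\int_0^\infty\xi^\alpha Ve^{-s\xi}\,d\xi .
\]
By uniqueness of the Laplace transform, $\xi^\alpha V$ is a primitive of $\xi^\alpha(\beta E_*+\alpha V/\xi)$. So $V'=\beta E_*$ on $(0,\infty)$, and $V(0+)=0$. Hence $\Omega(\xi)=|A(\xi)|^2-\beta\int_0^\xi E$ satisfies $\Omega+\Omega(\cdot-k)=0$ almost everywhere. Since $\Omega=0$ on $(-\infty,0]$, it vanishes almost everywhere.

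The identity $\Omega=0$ is Hermitian in $g$. Polarize it, and concentrate the two functions at $a$ and at $1$. We find that $H=F_a\overline{F_1}$ is locally absolutely continuous on $(0,\infty)$, up to a null set, with
\[
H'=\Big(\frac\alpha\xi+\frac\alpha{\xi+k}-\beta(a+1)\Big)H .
\]
By Lemma \ref{lem:modulus}, $|H|$ solves the same equation. So $H/|H|$ is constant. Put $\phi=\hp/|\hp|$ and $h_a(\xi)=\phi(a\xi)\overline{\phi(\xi)}$. We have shown that, for all $a,k>0$,
\[
h_a(\xi+k)=\kappa_a(k)\,h_a(\xi)\qquad\text{for a.e. }\xi>0,
\]
with a unimodular constant $\kappa_a(k)$.

The function $\kappa_a$ is multiplicative, and it is continuous because translation is continuous on $L^1_{\mathrm{loc}}$. Hence $\kappa_a(k)=e^{i\vartheta(a)k}$ with $\vartheta(a)\in\R$, and $h_a$ is a constant multiple of $e^{i\vartheta(a)\xi}$. The relation $h_{aa'}(\xi)=h_a(a'\xi)h_{a'}(\xi)$ gives $\vartheta(aa')=a'\vartheta(a)+\vartheta(a')$. By symmetry in $a$ and $a'$, it follows that $\vartheta(a)=\vartheta_0(a-1)$ for a real constant $\vartheta_0$.

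Consequently, every dilation multiplies $\phi(\xi)e^{-i\vartheta_0\xi}$ by a constant. The same argument in the variable $\log\xi$ shows that this function is a multiple of $\xi^{i\vartheta_1}$ with $\vartheta_1\in\R$. Together with Lemma \ref{lem:modulus}, this is \eqref{cauchy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Cauchy wavelets have a Nyquist density by Theorem \ref{thm:seip}. Conversely, suppose that $\psi$ has a Nyquist density. By Theorem \ref{thm:near}, it equals $\rho_\psi$.

Let $f\in\mathcal F$ with $\|f\|_\infty\le1/2$. If $J(f)<0$, then Proposition \ref{prop:repeat} gives a weight with $D^+(\rho_w)<\rho_\psi$. Proposition \ref{prop:weight} then gives a frame with $D^+(\Lambda)<\rho_\psi$, a contradiction. If $J(f)>0$, the same results give a Riesz sequence with $D^-(\Lambda)>\rho_\psi$, again a contradiction. So $J(f)=0$.

Replacing $f$ by $tf$ in \eqref{eq:J} and comparing powers of $t$ yields \eqref{eq:vanish}. Lemmas \ref{lem:real} and \ref{lem:phase} now prove (i) and (ii). Finally, having no Nyquist density means that the infimum of $D^+$ over frames is less than the supremum of $D^-$ over Riesz sequences. This is the last assertion.
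\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Wavelets in the Hardy space}
Among the Morse wavelets $\hp(\xi)=\xi^\gamma e^{-\xi^\kappa}$, with $\gamma,\kappa>0$, only those with $\kappa=1$ have a Nyquist density. The Laguerre wavelets of positive order are associated with the higher hyperbolic Landau levels. Their Fourier transforms have positive zeros, so none of them has a Nyquist density. The critical value found in \cite{as} for Fuchsian orbits thus has no counterpart for general point sets.

\subsection{Real wavelets}
Theorem \ref{thm:main}(ii) covers every real admissible wavelet, including the Haar, Daubechies and Mexican hat wavelets.

For the Poisson wavelet $\hp(\xi)=|\xi|^\gamma e^{-2\pi|\xi|}$, $\gamma>0$, the wavelet transform identifies $L^2(\R)$ with the space of harmonic functions in $L^2((\im z)^{2\gamma-1}dA)$ on the upper half-plane. By Lemma \ref{lem:compare}, each of these harmonic Bergman spaces has a sampling set $\Lambda_1$ and an interpolation set $\Lambda_2$ with $D_S^+(\Lambda_1)<D_S^-(\Lambda_2)$. Seip's theorem therefore has no harmonic analogue.

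\subsection{Band-limited wavelets}
For these wavelets an explicit weight shows how large the gap is.

\begin{theorem}\label{thm:band}
Let $\psi\in\cH$ be admissible. Suppose that the essential support of $\xi\mapsto\hp(\pm\xi)$, $\xi>0$, has convex hull $[l_\pm,L_\pm]\subseteq(0,\infty)$. For every $\ve>0$, there are a frame $\cW(\psi,\Lambda_1)$ and a Riesz sequence $\cW(\psi,\Lambda_2)$ with
\[
D^+(\Lambda_1)<\sum_\pm l_\pm+\ve,\qquad D^-(\Lambda_2)>\sum_\pm L_\pm-\ve .
\]
\end{theorem}
\begin{proof}
Let $F$ be the $P$-periodic function equal to $e^{\theta s}$ on $[0,P)$, and take $w(b,a)=F(\log a)$. Put $q_\pm(u)=e^up_\pm(u)$. By \eqref{eq:shift}, $\rho_w$ is a $P$-periodic function of $\log a$ with mean
\[
\sum_\pm\frac1P\int_0^P\frac{F\star q_\pm}{F\star p_\pm}\,dv .
\]
The quotient lies in $[l_\pm,L_\pm]$. Outside a set of length at most $\log(L_\pm/l_\pm)$ in each period, it equals
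\[
\int e^{(\theta+1)u}p_\pm(u)\,du\Big/\int e^{\theta u}p_\pm(u)\,du .
\]
This tends to $l_\pm$ as $\theta\to-\infty$ and to $L_\pm$ as $\theta\to\infty$. Choose $\theta$, then $P$, and apply Proposition \ref{prop:weight}.
\end{proof}

For the Shannon wavelet, $l_\pm=1/2$ and $L_\pm=1$. This gives the values $1$ and $2$ stated in the introduction.

\begin{thebibliography}{99}
\bibitem{as} L.~D. Abreu and M.~Speckbacher, Affine density, von Neumann dimension and a problem of Perelomov, \emph{Adv. Math.} 407 (2022).
\bibitem{ab} G.~Ascensi and J.~Bruna, Model space results for the Gabor and wavelet transforms, \emph{IEEE Trans. Inform. Theory} 55 (2009).
\bibitem{balan} R.~Balan, Stability theorems for Fourier frames and wavelet Riesz bases, \emph{J. Fourier Anal. Appl.} 3 (1997).
\bibitem{bow} M.~Bownik, Selector form of Weaver's conjecture, Feichtinger's conjecture, and frame sparsification, arXiv:2405.18235.
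\bibitem{bcms} M.~Bownik, P.~Casazza, A.~W. Marcus and D.~Speegle, Improved bounds in Weaver and Feichtinger conjectures, \emph{J. Reine Angew. Math.} 749 (2019).
\bibitem{bv1} M.~Bownik and J.~T. van Velthoven, Frame redundancy and Beurling density, arXiv:2509.11887.
\bibitem{bv2} M.~Bownik and J.~T. van Velthoven, Riesz sequences near the critical density, arXiv:2609.21589.
\bibitem{dau} I.~Daubechies, The wavelet transform, time-frequency localization and signal analysis, \emph{IEEE Trans. Inform. Theory} 36 (1990).
\bibitem{fs} D.~Freeman and D.~Speegle, The discretization problem for continuous frames, \emph{Adv. Math.} 345 (2019).
\bibitem{hk} C.~Heil and G.~Kutyniok, Density of weighted wavelet frames, \emph{J. Geom. Anal.} 13 (2003).
\bibitem{hkpa} N.~Holighaus, G.~Koliander, Z.~Pr\r{u}\v{s}a and L.~D. Abreu, Characterization of analytic wavelet transforms and a new phaseless reconstruction algorithm, \emph{IEEE Trans. Signal Process.} 67 (2019).
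\bibitem{kut} G.~Kutyniok, \emph{Affine density in wavelet analysis}, Lecture Notes in Math. 1914, Springer, 2007.
\bibitem{landau} H.~J. Landau, Necessary density conditions for sampling and interpolation of certain entire functions, \emph{Acta Math.} 117 (1967).
\bibitem{lr} J.~Leake and M.~Ravichandran, Mixed determinants and the Kadison--Singer problem, \emph{Math. Ann.} 377 (2020).
\bibitem{mss1} A.~W. Marcus, D.~A. Spielman and N.~Srivastava, Interlacing families I: Bipartite Ramanujan graphs of all degrees, \emph{Ann. of Math.} 182 (2015).
\bibitem{mss2} A.~W. Marcus, D.~A. Spielman and N.~Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem, \emph{Ann. of Math.} 182 (2015).
\bibitem{rs} J.~Ramanathan and T.~Steger, Incompleteness of sparse coherent states, \emph{Appl. Comput. Harmon. Anal.} 2 (1995).
\bibitem{rav} M.~Ravichandran, Principal submatrices, restricted invertibility and a quantitative Gauss--Lucas theorem, arXiv:1609.04187.
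\bibitem{seip} K.~Seip, Beurling type density theorems in the unit disk, \emph{Invent. Math.} 113 (1993).
\bibitem{sz} W.~Sun and X.~Zhou, Density and stability of wavelet frames, \emph{Appl. Comput. Harmon. Anal.} 15 (2003).
\end{thebibliography}

\end{document}
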